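\documentclass[11pt]{amsart}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\HY}{\operatorname{HY}}
\newcommand{\CY}{\operatorname{CY}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\HKR}{H_{\mathrm{KR}}}
\newcommand{\FT}{\operatorname{FT}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\xx}{\mathbf x}
\newcommand{\yy}{\mathbf y}
\newcommand{\KB}{\mathbf K}
\newcommand{\e}{\varepsilon}

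\title{Torus link homology as a module}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the triply graded Khovanov--Rozansky homology of every positive torus link, and its $y$-ification, as a module over the homology of the unlink, with integer coefficients. This solves two problems of Hogancamp and Mellit, who computed the underlying graded abelian group.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper we identify the triply graded homology of each positive torus link with an explicit module of polynomial functions on jets of a curve.

After the special cases treated in \cite{EH,Hog17,Mel}, Hogancamp and Mellit \cite{HM} proved that $\HKR$ of a positive torus link is a free abelian group, supported in even homological degrees, and found a recursion for its Poincar\'e series. Later work has applied this recursion to other knots and colors \cite{CGHM,Con}. It has also matched the series with characters coming from shuffle theorems, affine Springer fibers and Cherednik algebras \cite{KO,BHM}.

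The homology has more structure than its Poincar\'e series records. For an $r$-component link, the $y$-ified homology $\HY$ of Gorsky and Hogancamp \cite{GH} is a module over
\[
\cA_r=\Z[x_1,\dots,x_r,y_1,\dots,y_r]\otimes\Lambda[\theta_1,\dots,\theta_r],
\]
and for coprime $m,n$ there is an injective splitting map
\begin{equation}\label{eq:split}
\HY(T(mr,nr))\longrightarrow \HY(T(m,n))^{\otimes r}.
\end{equation}
When $m=1$, so that the components are unknots, the image was computed over $\Q$ in \cite{GH}. It is a power of the ideal generated by alternating polynomials, which extends the ideal studied by Haiman \cite{Hai}; see also \cite{Tur}. Problems 1.12 and 1.15 of \cite{HM} ask for the module structure of $\HKR(T(mr,nr))$ and for the image of \eqref{eq:split} in general. As far as we know, both have remained open for torus links with knotted components. We solve them for all $m,n,r$.

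\subsection{Main results}

Let $m_1,\dots,m_r$ be positive integers with sum $N$. Let $p(z)$ and $\xi(z)$ be polynomials of degree less than $N$ whose coefficients are independent variables, commuting for $p$ and anticommuting for $\xi$. Let $\cS(m_1,\dots,m_r)$ be the ring obtained by adjoining these coefficients to $\Z[x_1,\dots,x_r]$. We grade it so that $z$ and the $x_i$ have degree $q$, $p(z)$ has degree $t$, and $\xi(z)$ has degree $a$. Put $\Delta=\prod_{i<j}(x_i-x_j)$.

For $r=1$ we write $J_m=\cS(m)$ and use the Taylor coefficients at $x$ as generators:
\[
p(z)=\sum_{j<m}u_j(z-x)^j,\qquad \xi(z)=\sum_{j<m}\xi_j(z-x)^j,\qquad y:=u_0,\quad \theta:=\xi_0 .
\]
Thus $\cA_1=J_1\subset J_2\subset\cdots$. In general, taking the first $m_i$ Taylor coefficients at $x_i$ gives an inclusion
\begin{equation}\label{eq:hermite}
J_{m_1}\otimes\cdots\otimes J_{m_r}\subset\cS(m_1,\dots,m_r).
\end{equation}
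By Hermite interpolation it becomes an equality once $\Delta$ is inverted.

\begin{definition}\label{def:H}
For submodules $H_1\subset J_{m_1}$ and $H_2\subset J_{m_2}$ and $\ell\ge0$, let
\[
H_1*_\ell H_2=\Bigl\{\ \frac{f}{(x_1-x_2)^\ell}\Big|_{x_1=x_2=x}\ :\ f\in (H_1\otimes H_2)\cap(x_1-x_2)^\ell\cS(m_1,m_2)\Bigr\}\subset J_{m_1+m_2}.
\]
For coprime $m,n\ge1$ define $H(m,n)\subset J_m$ by the following rules.
\begin{enumerate}
\item $H(1,n)=H(m,1)=J_1$.
\item If $m,n\geq2$, write $(m,n)=(m_1,n_1)+(m_2,n_2)$ with positive entries and $m_1n_2-m_2n_1=1$. Then $H(m,n)=H(m_1,n_1)*_{m_2n_1}H(m_2,n_2)$.
\end{enumerate}
Finally, for $r\ge1$ put
\[
M_r(m,n)=\bigl\{f\in H(m,n)^{\otimes r}\ :\ \Delta^{mn}\text{ divides }f\text{ in }\cS(m,\dots,m)\bigr\}.
\]
\end{definition}

So an element of $M_r(m,n)$ is a function of $r$ jets which vanishes to order $mn$ when two of the jets collide along a common curve.

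\begin{theorem}\label{thm:main}
Let $m,n\ge1$ be coprime, let $r\geq1$, and put $\delta=(m-1)(n-1)/2$. There are isomorphisms of triply graded $\cA_r$-modules
\[
\HY(T(mr,nr))\cong (q/t)^{r\delta}\,t^{-mn\binom r2}\,M_r(m,n).
\]
In particular $\HY(T(m,n))\cong(q/t)^\delta H(m,n)$. Under these isomorphisms the splitting map \eqref{eq:split} is, up to sign, the inclusion $M_r(m,n)\subset H(m,n)^{\otimes r}$.
\end{theorem}

Since $\HY$ of a torus link is free over $\Z[\yy]$, with quotient $\HKR$, we obtain the undeformed statement.

\begin{corollary}
Up to the same shift, $\HKR(T(mr,nr))\cong M_r(m,n)/(y_1,\dots,y_r)M_r(m,n)$ as a triply graded module over $\Z[x_1,\dots,x_r]\otimes\Lambda[\theta_1,\dots,\theta_r]$.
\end{corollary}

\begin{example}
The module $H(2,3)=J_1*_1J_1$ has $J_1$-basis $1,u_1,\xi_1$. These are the limits of $x_1-x_2$, $y_1-y_2$ and $\theta_1-\theta_2$ divided by $x_1-x_2$. The module $H(3,4)=J_1*_2H(2,3)$ has $J_1$-basis
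\[
1,\ u_1,\ u_1^2,\ u_1^3,\ u_2;\qquad \xi_1,\ u_1\xi_1,\ u_1^2\xi_1,\ \xi_2,\ u_1\xi_2-u_2\xi_1;\qquad \xi_1\xi_2 .
\]
For instance $u_2$ comes from $y_1-y_2-(x_1-x_2)p'(x_2)$. The first torus link with knotted components, $T(4,6)$, is worked out in \S\ref{s:comparison}.
\end{example}

The isomorphisms come from a construction which applies to every braid.

\begin{theorem}\label{thm:jet}
Let $\beta$ be a braid whose components have $m_1,\dots,m_r$ strands. There is a homogeneous \emph{jet map}
\[
\Phi_\beta:\HY(\beta)\to\cS(m_1,\dots,m_r),
\]
defined up to sign. It is invariant under conjugation and positive stabilization. It is compatible with crossing changes, split unions, and multiplication by the homology of pure braids, as in Proposition \ref{prop:properties}. For $\beta=(\sigma_1\cdots\sigma_{mr-1})^{nr}$ it is injective, with image $\Delta^{-mn}M_r(m,n)$.
\end{theorem}

The jet map is obtained by adding infinitely many full twists. Such limits were studied in \cite{Hog18,AH}, and their relation to affine charts of the Hilbert scheme was proposed in \cite{GNR}. Interpolation coordinates appear in \cite{HRW}. The closest precedent is \cite{BGHW}, where the stable $y$-ified homology of full twists is computed as a localization at a Vandermonde determinant. For alternating polynomials, a map of similar shape to a weighted polynomial ring was introduced by Lee and Li \cite{LL}. The parity theorem of \cite{HM} and a formula from \cite{CGHM} are inputs to our proof.

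The proof has three steps. We first show that $\Phi$ is injective for a family of knots. We then apply this to the knot obtained from a two-component link by inserting a \emph{negative} crossing, and deduce that the divisibility condition is the only one. Freeness over $\Z[\yy]$ reduces the general case to two components.

\subsection{Open problems}

Our description of $H(m,n)$ is recursive, and we do not give a closed list of generators. By Proposition \ref{prop:properties}(5), $H(m,n+m)$ contains the product of $H(m,n)$ with the jets of the homology of the full twist on $m$ strands. We have not proved that this containment is an equality.

\begin{problem}
Is the multiplication $\HY(T(M,M))\otimes\HY(T(M,N))\to\HY(T(M,M+N))$ surjective for all $M,N\geq 1$?
\end{problem}

\subsection{Organization}

\S\ref{s:prelim} recalls $y$-ification and the recursion of \cite{HM}. In \S\ref{s:jet} we construct the jet map, and in \S\ref{s:torus} we prove Theorems \ref{thm:main} and \ref{thm:jet}. In \S\ref{s:comparison} we compare with known computations.

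\section{Preliminaries}\label{s:prelim}

\subsection{Rouquier complexes and $y$-ification}

We use the normalization of \cite{HM}. The internal, Hochschild and homological degrees are $Q,A,T$, and $q=Q^2$, $a=AQ^{-2}$, $t=T^2Q^{-2}$. A triply graded abelian group is \emph{even} if it is free and supported in even $T$-degrees.

Let $R=\Z[x_1,\dots,x_N]$ and $B_i=R\otimes_{R^{s_i}}R$. A prime denotes the right action on a bimodule. Let $\e:B_i\to R$ be multiplication, and let $\e^*:R\to B_i$ send $1$ to $x_i-x'_{i+1}$. The Rouquier complexes are
\[
F(\sigma_i)=(B_i\xrightarrow{\e}R),\qquad F(\sigma_i^{-1})=(R\xrightarrow{\e^*}q^{-1}B_i),
\]
with $R$ in $T$-degree zero. The group $\HKR(\beta)$ is the homology of $\HH(F(\beta))$.

Braids are read from left to right. Strand $i$ begins at position $i$, ends at position $\pi(i)$, and carries a variable $y_i$ of degree $t$. To form $F^y(\sigma_i)$ and $F^y(\sigma_i^{-1})$, add to the differential the backward component $(y_i-y_{i+1})\e^*$ or $(y_i-y_{i+1})\e$ respectively. Tensor products give curved complexes $F^y(\beta)$ with
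\[
D^2=\sum_i y_i(x_i-x'_{\pi(i)}).
\]
Applying $\HH$ and setting $y_i=y_{\pi(i)}$ gives a complex $\CY(\beta)$, whose homology is $\HY(\beta)$.

The following facts are established in \cite{GH} over $\Q$. We indicate why they hold over $\Z$.

\begin{enumerate}
\item[(Y1)] The integral Rouquier complexes satisfy the braid relations \cite{Kra}. They are therefore invertible, and their endomorphism complexes have homology $R$, in $T$-degree zero. Filtering by powers of $\yy$, we see that the equivalence between two words for the same braid lifts uniquely to $F^y$. So $F^y(\beta)$ is invertible, and is well defined up to an equivalence which is unique up to sign.
\item[(Y2)] Differentiating $D^2$ with respect to $y_i$ shows that $x_i$ and $x'_{\pi(i)}$ are homotopic.
\item[(Y3)] If Ext classes are allowed as morphisms, then $\HY(\beta)$ is the group of morphisms from $F^y(1)$ to $F^y(\beta)$ after setting $y_i=y_{\pi(i)}$. This gives associative products $\HY(\gamma)\otimes\HY(\beta)\to\HY(\gamma\beta)$ for pure $\gamma$. It also gives conjugation isomorphisms which respect the products. Conjugation acts on $\HY(1)=\cA_N$ by permuting the variables, as one checks after inverting $\Delta$.
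\item[(Y4)] The Hochschild cohomology of a Bott--Samelson bimodule is free over $\Z$. So the external product $\HY(\beta)\otimes\HY(\beta')\to\HY(\beta\sqcup\beta')$ is an isomorphism when both factors are free over $\Z$.
\item[(Y5)] If $\HKR(\beta)$ is even, the $\yy$-adic spectral sequence degenerates. Then $\HY(\beta)$ is even and free over $\Z[y_1,\dots,y_r]$, with one variable for each component, and its reduction modulo $\yy$ is $\HKR(\beta)$.
\end{enumerate}

\subsection{Maps at a crossing}

Write $\sigma=\sigma_i$, $x=x_i-x_{i+1}$ and $y=y_i-y_{i+1}$. Define
\[
\psi:F^y(\sigma)\to F^y(\sigma^{-1}),\qquad \alpha:F^y(\sigma^{-1})\to F^y(\sigma)
\]
as follows. The map $\psi$ is the identity on $B_i$ and $y$ on $R$. The map $\alpha$ is $x_i-x_i'$ on $B_i$ and zero on $R$. Both are closed, of degrees $t$ and $q/t$. Both composites equal $x_i-x_i'$, so by (Y2)
\begin{equation}\label{eq:psialpha}
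\psi\alpha\simeq x,\qquad \alpha\psi\simeq x .
\end{equation}
Cancelling the two copies of $B_i$ in the cone of $\psi$ leaves the copies $R_\pm$ of $R$ coming from $\sigma^{\pm1}$, with differentials
\begin{equation}\label{eq:cone}
R_-\xrightarrow{\ x\ }R_+,\qquad R_+\xrightarrow{\ y\ }R_- .
\end{equation}
Hence $\psi$ becomes an equivalence if either $x$ or $y$ is inverted.

\begin{lemma}\label{lem:triangles}
Suppose that strands $i$ and $i+1$ of $\beta$ lie on different components. Let $\mu:\HY(\beta)\to\HY(\sigma\beta)$ be induced by reduction modulo $y$ and the inclusion $R\to F(\sigma)$.
\begin{enumerate}
\item There is a long exact sequence
\[
\cdots\to\HY(\sigma^2\beta)\xrightarrow{\psi}\HY(\beta)\xrightarrow{\mu}\HY(\sigma\beta)\to\cdots,
\]
whose connecting map has odd $T$-degree. The same holds with a pure braid inserted on the left, compatibly with products.
\item Suppose that $\HKR$ is even for $\beta$ and $\sigma^{\pm1}\beta$, and that $\psi:\HY(\sigma\beta)\to\HY(\sigma^{-1}\beta)$ is zero. Put $M=\HY(\beta)$. Then $\mu$ induces $M/(x,y)M\cong\HY(\sigma\beta)$, and $\HY(\sigma^{-1}\beta)$ is isomorphic to the kernel of $x$ on $M/yM$.
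\end{enumerate}
\end{lemma}

\begin{proof}
(1) The cone of the first map is obtained by tensoring \eqref{eq:cone} with $F^y(\sigma\beta)$ and closing up. Here $y$ is not a zero divisor, so projection onto $R_-$ modulo $y$ has contractible kernel. The cone is thus equivalent to $\CY(\sigma\beta)$. The resulting map from $\CY(\beta)$ is induced by the projection $F(\sigma^{-1})\to R$, tensored with $F(\sigma)$. This generates the infinite cyclic group of degree zero morphisms $R\to F(\sigma)$, so it is the inclusion up to sign.

(2) By \eqref{eq:cone}, the cone of $\psi:\CY(\sigma\beta)\to\CY(\sigma^{-1}\beta)$ is the cone of $x$ on $\CY(\beta)/y$. By (Y5) the homology of $\CY(\beta)/y$ is $M/yM$. So the homology of the cone consists of $\ker x$, in the parity of $R_-$, and $\operatorname{coker}x$, in the parity of $R_+$. Since $\psi$ is zero on homology, these two parts are $\HY(\sigma^{-1}\beta)$ and $\HY(\sigma\beta)$. The second identification is induced by the inclusion of $R_+$.
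\end{proof}

We need the following explicit form of the positive Markov move.

\begin{lemma}\label{lem:markov}
The map $f\mapsto\mu(1\otimes f)$ is an isomorphism $\HY(\beta)\to\HY(\sigma_1(1\sqcup\beta))$.
\end{lemma}

\begin{proof}
It suffices to work modulo $\yy$. Let $R'=\Z[x_2,\dots,x_{N+1}]$. Let $\Tr$ denote the Koszul complex on $x_1-x_1'$, viewed in the derived category of $R'$-bimodules. Both $\Tr(B_1)$ and $\Tr(R)$ have cohomology $R'[x_1]$ in degrees $0$ and $1$. The map $\e$ induces $x_1-x_2$ in degree $0$ and an isomorphism in degree $1$. So $\e$ and the unit give an isomorphism $\Tr(B_1)\oplus R'\to\Tr(R)$. Therefore
\[
\HH(B_1\otimes(1\sqcup X))\oplus\HH(X)\to\HH(1\sqcup X)
\]
is an isomorphism, naturally in $X$, and the lemma follows.
\end{proof}

Suppose that $\beta$ is positive and that its components are divided into groups. We may change crossings from positive to negative so that each group passes over all later ones. The result is conjugate to the split union of the sub-braids formed by the groups. We call this \emph{layering}. If components $i$ and $j$ lie in different groups, the number of changes between them is their linking number. The composite of the corresponding maps $\psi$ becomes an isomorphism when all such $y_i-y_j$ are inverted, and also when all such $x_i-x_j$ are inverted.

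A \emph{splitting map} is any composite of maps $\psi$, at crossings between different components, which ends at a conjugate of the split union of the components.

\begin{lemma}\label{lem:unique}
For a pure braid $\gamma$, any two splitting maps $\HY(\gamma)\to\cA_N$ agree up to sign.
\end{lemma}

\begin{proof}
Let $\Delta_y=\prod_{i<j}(y_i-y_j)$. After inverting $\Delta$, or $\Delta_y$, the morphisms $F^y(\gamma)\to F^y(1)$ form a free module of rank one, generated by either splitting map. The ratio of the two maps is thus a unit in both $\Z[\xx,\yy,\Delta^{-1}]$ and $\Z[\xx,\yy,\Delta_y^{-1}]$, so it is $\pm1$. Finally, $\cA_N$ is torsion free.
\end{proof}

\subsection{The recursion of Hogancamp and Mellit}

On $N\ge2$ strands put $c_j=\sigma_j\cdots\sigma_{N-1}$, and define
\[
b_N(i,k,l)=\sigma_1\cdots\sigma_i\,c_1^k\,c_2^l\qquad(0\le i\le N-1,\ \ k,l\ge0).
\]
Since $\sigma_{j+1}c_1=c_1\sigma_j$, for $i,k\ge1$ we have
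\begin{equation}\label{eq:change}
\sigma_1^{-2}b_N(i,k,l)=c_2\,b_N(i-1,k-1,l),\quad\text{which is conjugate to }b_N(i-1,k-1,l+1).
\end{equation}
For a braid $\beta$ with $N$ strands, $r$ components and exponent sum $e$, put $\delta(\beta)=(e-N+r)/2$. If $r=1$, put $\overline H(\beta)=\HY(\beta)/(x_1,y_1)\HY(\beta)$.

\begin{proposition}[\cite{HM,CGHM}]\label{prop:HM}
Let $b=b_N(i,k,l)$. Then $\HKR(b)$ is even. If the closure of $b$ is a knot, the following also hold.
\begin{enumerate}
\item $\HY(b)$ is free of finite rank over $\Z[x_1,y_1]$.
\item If $i,k\ge1$, then $\alpha:\overline H(\sigma_1^{-2}b)\to\overline H(b)$ is injective.
\item The Poincar\'e series of $\overline H(b)$ at $t=1$ is bounded above, coefficient by coefficient, by
\[
q^{\delta(b)}\,(1+a)\prod_{j\ge1}\frac{1+aq^{-j}}{1-q^{-j}} .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Statement (2) is implicit in the proof of \cite[Theorem 3.5]{HM}. To make it visible, we transcribe that proof to $N$ strands. We omit $F$ and $\otimes$, and write $Y^+=1\sqcup Y$.

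After a left-right reflection, the complexes $\KB_h$ of \cite{Hog18}, recalled in \cite[\S2.4]{HM}, live on the first $h$ strands and absorb all braids on those strands. The complex $\KB_1$ is the cone of $x_1$, and
\[
\HH(\KB_{h+1}Y^+)\simeq(t^h+a)\HH(\KB_hY),\qquad
\KB_h\,\sigma_h\cdots\sigma_1\sigma_1\cdots\sigma_h\simeq t^{-h}(\KB_{h+1}\to q\KB_h).
\]
They also slide through crossings: $\KB_h\sigma_h\cdots\sigma_1\simeq\sigma_h\cdots\sigma_1\KB_h^+$.

Let $v\in\{0,1\}^N$ have $h$ ones. Let $\rho_v$ be the positive shuffle braid which carries the first $h$ strands to the positions of the ones. Then
\[
\rho_{0v}=\sigma_h\cdots\sigma_1\rho_v^+,\qquad \rho_{1v}=\rho_v^+,\qquad \rho_{v0}=\rho_v,\qquad \rho_{v1}=c_{h+1}\rho_v .
\]
For $w=0^{k_0}10^{k_1}\cdots10^{k_h}$, with $k_h=0$ if $h=N$, put
\[
X(v,w)=\KB_h\,\rho_v\,c_1^{k_0}c_2^{k_1}\cdots c_{h+1}^{k_h}.
\]
Use the relations above, the identity $\rho_v^+c_1=c_1\rho_v$, and the Markov moves. After applying $\HH$ we obtain, with $h$ the number of ones in $v$,
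\begin{align*}
X(1v,1w)&\sim(t^h+a)X(v,w),&X(1v,0w)&\sim X(v1,w),\\
X(0v,1w)&\sim X(v,w1),&X(0v,0w)&\sim t^{-h}\bigl(X(v1,w1)\to qX(v0,w0)\bigr).
\end{align*}
This is the recursion of \cite{HM} for the reversed sequences. The induction there shows that every $\HH(X(v,w))$ has even homology.

Now $\KB_1b=X(0^i10^{N-1-i},0^k10^l)$. Since the cone of $x_1$ has even homology, $\HKR(b)$ is even and free over $\Z[x_1]$. For a knot, (Y5) then shows that $\HY(b)$ is free over $\Z[x_1,y_1]$, and that $\overline H(b)$ is the homology of $\HH(\KB_1b)$.

For (2), take $h=1$ in the last rule. It comes from a map $qt^{-1}\KB_1\to\KB_1\sigma_1^2$, tensored with $\sigma_1^{-2}b$. All three terms are even, so this map is injective on homology. On two strands, the morphisms $R\to F(\sigma_1^2)$ form the module $qt^{-1}R\oplus R/(x_1-x_2)$, with first summand generated by $\alpha$. As $x_1$ acts injectively on this module, every map $qt^{-1}\KB_1\to\KB_1\sigma_1^2$ is an integer multiple of $\alpha$. Hence $\alpha$ is injective.

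By \cite[Theorems 1 and 3]{CGHM}, there is a partition $\tau$ of size $\delta(b)$ such that the Poincar\'e series of $\overline H(b)$ at $t=1$ is
\[
\sum_{\lambda\subset\tau}q^{\delta(b)-|\lambda|}(1+a)^{\#\{\text{addable boxes of }\lambda\}} .
\]
This shows that the rank in (1) is finite. Extending the sum to all partitions gives (3).
\end{proof}

\section{The jet map}\label{s:jet}

Let $\cS_N=\cS(1,\dots,1)$, so that $\cA_N\subset\cS_N\subset\cA_N[\Delta^{-1}]$. For a braid $\beta$ with permutation $\pi$, put $\cS_\beta=\cS_N/(x_i-x_{\pi(i)})$. If the components of $\beta$ have $m_1,\dots,m_r$ strands, then $\cS_\beta=\cS(m_1,\dots,m_r)$.

\subsection{Full twists}

Let $\FT=\FT_N=c_1^N$, and put
\[
I^{(k)}=\bigcap_{i<j}(x_i-x_j,\ y_i-y_j,\ \theta_i-\theta_j)^k\subset\cA_N .
\]
The first statement below is an integral form of a result of \cite{GH}.

\begin{proposition}\label{prop:FT}
The splitting map identifies $\HY(\FT^k)$ with $I^{(k)}$, compatibly with products. Moreover $\bigcup_k\Delta^{-k}I^{(k)}=\cS_N$.
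\end{proposition}

\begin{proof}
Let $N=2$ and $\mathfrak n=I^{(1)}$. Parity and Lemma \ref{lem:triangles}(1) give exact sequences
\[
0\to\HY(\sigma^{2k+2})\to\HY(\sigma^{2k})\to\HY(\sigma^{2k+1})\to0 .
\]
The map $\mu:\cA_2\to\HY(\sigma)$ kills $x_1-x_2$ and $y_1-y_2$. It also kills $\theta_1-\theta_2$: this derivation annihilates $x_1+x_2$, and so lifts to $\HH^1(B_1)$. By Lemma \ref{lem:markov}, the kernel of $\mu$ is exactly $\mathfrak n$. Thus $\HY(\sigma^2)=\mathfrak n$.

Suppose that $\HY(\sigma^{2k})=\mathfrak n^k$. Taking products shows that $\HY(\sigma^{2k+2})\supset\mathfrak n^{k+1}$, so $\mathfrak n^k/\mathfrak n^{k+1}$ surjects onto $\HY(\sigma^{2k+1})$. Both are free of rank $4k+2$ over $\Z[x_1,y_1]$, the latter by the recursion. Hence $\HY(\sigma^{2k+2})=\mathfrak n^{k+1}$.

For general $N$, the splitting map is injective by (Y5). Its image $M$ is free over $\Z[\yy]$, so $M$ is the intersection of its localizations at the primes of height one. At a prime other than the $(y_i-y_j)$, the splitting map is an isomorphism. Now factor it through the layering which keeps only strands $i$ and $j$ together; this is allowed by Lemma \ref{lem:unique}. We find that $M\subset(x_i-x_j,y_i-y_j,\theta_i-\theta_j)^k$, with equality after localizing at $(y_i-y_j)$. So $M=I^{(k)}$.

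In $\cS_N$, both $y_i-y_j$ and $\theta_i-\theta_j$ are divisible by $x_i-x_j$. As $\cS_N$ is free over $\Z[\xx]$, it follows that $I^{(k)}\subset\Delta^k\cS_N$. Conversely, by Cramer's rule, $\Delta$ times a coefficient of $p$ or $\xi$ is a determinant which lies in $I^{(1)}$. These coefficients generate $\cS_N$ over $\Z[\xx]$.
\end{proof}

\subsection{Infinitely many full twists}

The sum $\bigoplus_k\HY(\FT^k\beta)$ is a module over $\bigoplus_kI^{(k)}$. Define
\[
\HY_\infty(\beta)=\varinjlim\bigl(\HY(\beta)\to\HY(\FT\beta)\to\HY(\FT^2\beta)\to\cdots\bigr),
\]
where the maps are multiplication by $\Delta\in I^{(1)}=\HY(\FT)$, regraded to have degree zero. By Proposition \ref{prop:FT} this is a module over $\cS_N$, and $\HY_\infty(1)=\cS_N$. Maps applied to the factor $\beta$ induce $\cS_N$-linear maps. By (Y3) and Lemma \ref{lem:unique}, conjugation induces isomorphisms which are linear up to the corresponding permutation of the $x_i$.

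An \emph{$\alpha$-morphism} is a composite of maps $\alpha$ at crossings and of the equivalences in (Y1).

\begin{lemma}\label{lem:alpha}
Every $\alpha$-morphism induces an isomorphism on $\HY_\infty$.
\end{lemma}

\begin{proof}
We first claim that any $\alpha$-morphism $f:F^y(\beta)\to F^y(\FT\beta)$ is $\pm\Delta\otimes\mathrm{id}$. By invertibility, $f=g\otimes\mathrm{id}$ for some $g\in\HY(\FT)$. Linking numbers show that each pair of strands is involved in exactly one of the crossing changes. Undoing these changes with $\psi$ gives a splitting map for $\FT$, and by \eqref{eq:psialpha} it sends $g$ to $\pm\Delta$. The claim follows from Lemma \ref{lem:unique} and Proposition \ref{prop:FT}.

Now consider a single map $\alpha:F^y(\beta)\to F^y(\gamma\beta)$, where $\gamma$ is conjugate to some $\sigma_i^2$. The full twist is central, and is the product of the standard generators of the pure braid group. So $\FT\gamma^{-1}$ is a product of conjugates of squares $\sigma_j^2$, and there is an $\alpha$-morphism $\alpha':F^y(\gamma\beta)\to F^y(\FT\beta)$. Tensor on the left with powers of $\FT$. By the claim, the composites of $\alpha$ and $\alpha'$ in either order are, up to sign, the transition maps of the two direct systems.
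\end{proof}

\begin{proposition}\label{prop:rankone}
For every braid $\beta$, the module $\HY_\infty(\beta)$ is free of rank one over $\cS_\beta$.
\end{proposition}

\begin{proof}
If $\beta$ is pure, then for large $k$ the braid $\FT^k\beta^{-1}$ is a product of conjugates of squares $\sigma_j^2$. So both $\beta$ and $1$ have $\alpha$-morphisms to $\FT^k$, and Lemma \ref{lem:alpha} applies.

Up to conjugation, any braid is obtained from a pure one by repeatedly multiplying on the left by a generator which joins two components. So assume the result for $\beta$, and let $\sigma=\sigma_i$ join two of its components. Lemma \ref{lem:triangles}(1) gives a long exact sequence
\[
\cdots\to\HY_\infty(\sigma^2\beta)\xrightarrow{\psi}\HY_\infty(\beta)\xrightarrow{\mu}\HY_\infty(\sigma\beta)\to\cdots .
\]
Identify the first two terms by $\alpha$. By \eqref{eq:psialpha}, $\psi$ becomes multiplication by $x_i-x_{i+1}$ on $\cS_\beta$. This is injective, with cokernel $\cS_{\sigma\beta}$.
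\end{proof}

The only homogeneous units of $\cS_\beta$ are $\pm1$, so a homogeneous generator of $\HY_\infty(\beta)$ is unique up to sign.

\begin{definition}
The \emph{jet map} $\Phi_\beta$ is the composite $\HY(\beta)\to\HY_\infty(\beta)\cong\cS_\beta$.
\end{definition}

The proof above shows that $\Phi_\beta$ multiplies degrees by $(t/q)^{\delta(\beta)}$.

\subsection{Properties}

\begin{proposition}\label{prop:properties}
The following hold up to sign.
\begin{enumerate}
\item $\Phi$ is $\cA_N$-linear and invariant under conjugation. The image of $\Phi_{\FT^k}$ is $\Delta^{-k}I^{(k)}$.
\item At a crossing between strands $i$ and $j$, we have $\Phi\alpha=\Phi$ and $\Phi\psi=(x_i-x_j)\Phi$.
\item In the situation of Lemma \ref{lem:triangles}, $\Phi\mu=\Phi|_{x_i=x_{i+1}}$.
\item $\Phi_{\beta\sqcup\beta'}(f\otimes f')=\Phi_\beta(f)\Phi_{\beta'}(f')$.
\item If $\gamma$ is pure, then $\Phi_{\gamma\beta}(gf)=\Phi_\gamma(g)\Phi_\beta(f)$.
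\end{enumerate}
In (4), $\cS_\beta$ and $\cS_{\beta'}$ map to $\cS_{\beta\sqcup\beta'}$ by reducing $p$ and $\xi$ modulo $\prod(z-x_i)$, the product being over the strands of $\beta$ or of $\beta'$.
\end{proposition}

\begin{proof}
Conjugation, $\alpha$ and $\mu$ send generators of $\HY_\infty$ to generators. Together with \eqref{eq:psialpha}, this gives (1), (2) and (3). For (5), apply an $\alpha$-morphism from $\gamma$ to $\FT^k$. The statement then becomes the definition of the $\cS_N$-action.

For (4), fix an $\alpha$-morphism from $\FT_N\sqcup\FT_{N'}$ to $\FT_{N+N'}$. Its tensor powers, composed with the external product, induce a map
\[
\HY_\infty(\beta)\otimes\HY_\infty(\beta')\to\HY_\infty(\beta\sqcup\beta').
\]
For trivial braids, \eqref{eq:psialpha} shows that this is the inclusion $\cS_N\otimes\cS_{N'}\subset\cS_{N+N'}$. In general it is linear over $\cS_N\otimes\cS_{N'}$, and it commutes with $\alpha$ and $\mu$ on either factor. By (1), we may assume that $\beta$ and $\beta'$ have the form used in the proof of Proposition \ref{prop:rankone}. Their generators are then obtained from $1$ by applying $\alpha^{\pm1}$ and $\mu$. So the product of the generators maps to a generator.
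\end{proof}

By (3) and (4), the isomorphism of Lemma \ref{lem:markov} commutes with $\Phi$. This is the invariance under positive stabilization.

\begin{lemma}\label{lem:one}
If $\beta$ is positive, then $1$ lies in the image of $\Phi_\beta$.
\end{lemma}

\begin{proof}
By \cite[Theorem 3.2.9]{GP}, a positive braid is conjugate either to $\sigma_i^2\beta'$ with $\beta'$ positive, or to a product of distinct generators. In the first case use induction on the length and Proposition \ref{prop:properties}(2). In the second, apply the maps $\mu$ to $1\in\cA_N$.
\end{proof}

\section{Torus links}\label{s:torus}

\subsection{Injectivity for knots}

\begin{theorem}\label{thm:injective}
If the closure of $b=b_N(i,k,l)$ is a knot, then $\Phi_b$ is injective.
\end{theorem}

\begin{proof}
Let $\overline J=\bigcup_mJ_m/(x,y)=\Z[u_1,u_2,\dots]\otimes\Lambda[\xi_0,\xi_1,\dots]$. The source and target of $\Phi_b$ are free over $\Z[x,y]$. So it suffices to show that the reduction $\overline\Phi:\overline H(b)\to\overline J$ is injective.

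Starting from $b$, repeatedly apply whichever of the following steps is possible:
\begin{enumerate}
\item[(i)] if $i\le N-2$ and $l\ge1$, pass to $b_N(i+1,k+1,l-1)$;
\item[(ii)] if $i=N-1$, rewrite the braid as $b_N(0,k+1,l)$;
\item[(iii)] if $i\le N-2$ and $l=0$, pass to the stabilization $b_{N+1}(i+1,0,k)$.
\end{enumerate}
Each step induces an injection on $\overline H$ which commutes with $\overline\Phi$ up to sign. For (i) this follows from \eqref{eq:change} and Propositions \ref{prop:HM}(2) and \ref{prop:properties}(2). For (iii) it follows from Lemma \ref{lem:markov}.

Step (i) lowers $l$, and (ii) preserves $l$ and cannot occur twice in a row. So (iii) occurs infinitely often. Step (ii) also occurs infinitely often. Otherwise so little would remain of $N-1-i$, which (i) lowers and (iii) preserves, that eventually only (iii) would occur. That forces $k=l=0$ and $i\leq N-2$, and then the closure is not a knot. Now (iii) increases $N$, (ii) increases $k+l$, and neither quantity ever decreases. We therefore reach braids $b'=b_N(i,k,0)$ with both $N$ and $k$ arbitrarily large.

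We claim that a given monomial of $\overline J$ lies in $\overline\Phi(\overline H(b'))$ once $N$ and $k$ are large. The image of $\Phi_{\FT_{j+1}}$ contains the coefficients of $z^j$ in $p$ and $\xi$. These become $u_j$ and $\xi_j$ when all the $x_i$ are set equal. Take a split union of such full twists, one for each factor of the monomial, and suppose that it has $d$ strands. It has an $\alpha$-morphism to $\FT_d$. So by Proposition \ref{prop:properties}(2) and (4), some element of the image of $\Phi_{\FT_d}$ specializes to the monomial. If $N,k\ge d$, then $c_1^k$ is $\FT_d\sqcup1$ times a positive braid. Hence $b'$ is conjugate to $(\FT_d\sqcup1)\beta'$ with $\beta'$ positive. The claim follows from Proposition \ref{prop:properties}(5) and Lemma \ref{lem:one}.

Forget the $t$-degree, and fix a degree in $q$ and $a$. The corresponding part of $\overline J$ has finite rank, so $\overline\Phi$ maps onto it once $N$ and $k$ are large. The Poincar\'e series of $\overline J$ at $t=1$ is
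\[
(1+a)\prod_{j\ge1}\frac{1+aq^{-j}}{1-q^{-j}} .
\]
By Proposition \ref{prop:HM}(3), the corresponding part of $\overline H(b')$ is a free abelian group of no larger rank. So $\overline\Phi$ is injective on it, and hence on the corresponding part of $\overline H(b)$.
\end{proof}

\subsection{Two components}

\begin{proposition}\label{prop:two}
Let $\beta$ be a positive braid with two components, joined by $\sigma=\sigma_1$. Let $\beta_1,\beta_2$ be their sub-braids and $\ell$ their linking number. Suppose that each of $\beta$, $\sigma\beta$, $\sigma^{-1}\beta$, $\beta_1$, $\beta_2$ has one strand or is conjugate to some $b_N(i,k,l)$. Let $H_j$ be the image of $\Phi_{\beta_j}$, and put $x=x_1-x_2$. Then $\Phi_\beta$ is injective, and
\[
x^\ell\,\operatorname{im}\Phi_\beta=(H_1\otimes H_2)\cap x^\ell\cS_\beta,\qquad\quad \operatorname{im}\Phi_{\sigma\beta}=H_1*_\ell H_2 .
\]
\end{proposition}

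\begin{proof}
Put $y=y_1-y_2$, $\cS=\cS_\beta$ and $\Lambda=\Z[x_2,y_2]$. All five braids have even homology. By Theorem \ref{thm:injective}, $\Phi$ is injective for those which close to knots.

\textbf{Step 1.} The splitting map $\HY(\beta)\to\HY(\beta_1)\otimes\HY(\beta_2)\cong H_1\otimes H_2$ is injective by (Y5). By Proposition \ref{prop:properties}(2) and (4) it equals $\pm x^\ell\Phi_\beta$. So $\Phi_\beta$ is injective, and
\[
M:=\operatorname{im}\Phi_\beta\ \subset\ \widetilde M:=x^{-\ell}(H_1\otimes H_2)\cap\cS .
\]
The splitting map becomes an isomorphism after inverting $x$ or $y$. Thus every element of $\widetilde M/M$ is killed by a power of the ideal $(x,y)$. We must show that $\widetilde M=M$.

\textbf{Step 2.} The map $\psi:\HY(\sigma\beta)\to\HY(\sigma^{-1}\beta)$ is zero. Indeed $\Phi\psi=\pm x\Phi$, the element $x$ is zero in $\cS_{\sigma^{-1}\beta}$, and $\Phi_{\sigma^{-1}\beta}$ is injective. So Lemma \ref{lem:triangles}(2) applies. Put
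\[
M'=\{f\in\cS[x^{-1}]\ :\ xf,\,yf\in M\}.
\]
The map $f\mapsto yf$ identifies $M'/M$ with the kernel of $x$ on $M/yM$. Hence $M'/M\cong\HY(\sigma^{-1}\beta)$, which is a free $\Lambda$-module of finite rank.

\textbf{Step 3.} Apply Lemma \ref{lem:triangles}(1) to $\sigma^{-2}\beta$. By parity we obtain an exact sequence
\[
0\to\HY(\beta)\xrightarrow{\psi}\HY(\sigma^{-2}\beta)\xrightarrow{\mu}\HY(\sigma^{-1}\beta)\to0 .
\]
Put $\Phi_-=x^{-1}\Phi_{\sigma^{-2}\beta}$, so that $\Phi_-\psi=\pm\Phi_\beta$, and let $M_-$ be its image. If $\Phi_-(g)\in\cS$, then $\Phi(\mu g)=0$ by Proposition \ref{prop:properties}(3). Then $\mu g=0$, and $g$ lies in the image of $\psi$. It follows that $\Phi_-$ is injective, and that
\[
M_-\cap\cS=M,\qquad M_-/M\cong\HY(\sigma^{-1}\beta).
\]
As $x$ and $y$ act by zero on this quotient, $M_-\subset M'$. By Step 2, $M_-/M$ and $M'/M$ have the same rank over $\Lambda$.

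\textbf{Step 4.} If $\widetilde M\ne M$, then by Step 1 there is an $f\in\widetilde M\cap M'$ which is not in $M$. By Step 3, $\lambda f\in M_-$ for some nonzero $\lambda\in\Lambda$. Since $f\in\cS$, this gives $\lambda f\in M_-\cap\cS=M$. But $M'/M$ is torsion free over $\Lambda$, a contradiction. This proves the first formula.

Finally, $\mu:\HY(\beta)\to\HY(\sigma\beta)$ is onto by Lemma \ref{lem:triangles}(2). So the second formula follows from the first and Proposition \ref{prop:properties}(3).
\end{proof}

\subsection{Proofs of the main theorems}

Write $\tau_{m,n}=(\sigma_1\cdots\sigma_{m-1})^n$. Up to conjugation, this braid rotates $m$ points on a circle by $n$ steps. More generally, suppose that $m$ points move on a circle without colliding, and that the angles they travel add up to $n$ full turns. Then the resulting braid is conjugate to $\tau_{m,n}$.

\begin{proposition}\label{prop:knots}
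For coprime $m,n\ge1$, the jet map identifies $\HY(\tau_{m,n})$ with $H(m,n)$.
\end{proposition}

\begin{proof}
Injectivity is Theorem \ref{thm:injective}. The case $m=1$ is trivial, and the case $n=1$ follows from Lemma \ref{lem:markov}. For $m,n\ge2$ we use induction on $m$, and apply Proposition \ref{prop:two} to $\beta=\sigma_1^{-1}\tau_{m,n}=c_2c_1^{n-1}$. This braid is conjugate to $b_m(0,n-1,1)$. We have $\sigma_1\beta=\tau_{m,n}=b_m(m-1,n-1,0)$, and $\sigma_1^{-1}\beta$ is conjugate to $b_m(m-2,n-2,1)$ by \eqref{eq:change}.

It remains to find the components. Label the points on the circle by $\Z/m$. Up to conjugation, $\beta$ rotates them by $n$ steps and then exchanges the adjacent points $0$ and $1$. Let $m_j,n_j$ be as in Definition \ref{def:H}, so that $m_1n-1=mn_1$ and $m_2n+1=mn_2$. The two cycles of $\beta$ are
\[
\{0,n,\dots,(m_1-1)n\}\qquad\text{and}\qquad\{1,1+n,\dots,1+(m_2-1)n\}.
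\]
If either cycle is deleted, the remaining points can be taken to move on the circle without colliding. Those of the first cycle travel $m_1n-1$ steps in total, and those of the second travel $m_2n+1$ steps. So the sub-braids are conjugate to $\tau_{m_1,n_1}$ and $\tau_{m_2,n_2}$. Counting crossings gives
\[
2\ell=n(m-1)-1-n_1(m_1-1)-n_2(m_2-1)=2m_2n_1 .
\]
Hence the image of the jet map is $H(m_1,n_1)*_{m_2n_1}H(m_2,n_2)=H(m,n)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:jet}]
The general statements of Theorem \ref{thm:jet} were proved in \S\ref{s:jet}. Let $\beta=\tau_{mr,nr}$ and $H=H(m,n)$. The sub-braid formed by any $j$ components of $\beta$ is conjugate to $\tau_{mj,nj}$, and any two components have linking number $mn$. Identify $\HY(\tau_{m,n})$ with $H$ by Proposition \ref{prop:knots}.

By Proposition \ref{prop:properties}(2) and (4), every splitting map $\HY(\beta)\to H^{\otimes r}$ equals $\pm\Delta^{mn}\Phi_\beta$. By (Y5) it is injective, and its image $M$ is free over $\Z[y_1,\dots,y_r]$. Clearly $M\subset M_r(m,n)$. The grading shift is that of $\Delta^{mn}\Phi_\beta$, since $\delta(\beta)=r\delta+mn\binom r2$. It remains to prove that $M=M_r(m,n)$.

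For $r=1$ there is nothing more to show. For $r=2$ this is Proposition \ref{prop:two}, because $\beta=b_{2m}(0,2n,0)$, $\sigma_1\beta=b_{2m}(1,2n,0)$, and $\sigma_1^{-1}\beta$ is conjugate to $b_{2m}(0,2n-1,1)$.

Let $r\ge3$. For $i<j$, let $M_{ij}\subset H^{\otimes r}$ be $M_2(m,n)\otimes H^{\otimes(r-2)}$, with the first factor in positions $i$ and $j$. Factor the splitting map through the layering which keeps only components $i$ and $j$ together. By the case $r=2$, the modules $M$ and $M_{ij}$ have the same localization at the prime $(y_i-y_j)$. At every other prime of height one in $\Z[\yy]$, the module $M$ has the same localization as $H^{\otimes r}$. Being free, $M$ is the intersection of these localizations. So it suffices to show that $M_r(m,n)\subset M_{ij}$.

Let $f\in M_r(m,n)$, and let $E=\Delta/(x_i-x_j)$. The inclusion
\[
\cS(m,m)\otimes J_m^{\otimes(r-2)}\subset\cS(m,\dots,m)
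\]
becomes an equality after inverting $E$. In the smaller ring, $E$ is not a zero divisor modulo $(x_i-x_j)^{mn}$. So $f$ is already divisible by $(x_i-x_j)^{mn}$ in the smaller ring.

Write $f=\sum_sf_s\otimes h_s$, with $f_s\in H^{\otimes2}$ and with $\{h_s\}$ a $\Z$-basis of $H^{\otimes(r-2)}$. The group $\cS(m,m)/(x_i-x_j)^{mn}$ is free over $\Z$, so each $f_s$ is divisible by $(x_i-x_j)^{mn}$. That is, $f_s\in M_2(m,n)$ and $f\in M_{ij}$.
\end{proof}

\section{Comparison with earlier computations}\label{s:comparison}

For $m=1$ we have $H(1,n)=J_1$, and $M_r(1,n)$ is the ideal $I^{(n)}$ of Proposition \ref{prop:FT}. Over $\Q$ this is the module found in \cite{GH}.

We next check $T(4,6)$ against \cite[Example 1.3]{HM}, in Hochschild degree zero. Put $x=x_1-x_2$ and $y=y_1-y_2$. The variables $x_2,y_2$ split off as a polynomial factor. So we may consider elements of $H(2,3)^{\otimes2}$ of the form
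\[
f=f_0+f_1\,p'(x_1)+f_2\,p'(x_2)+f_{12}\,p'(x_1)p'(x_2),
\]
with $f_0,f_1,f_2,f_{12}\in\Z[x,y]$ homogeneous of degree $d$. On cubics $p$ there are polynomial coordinates $y_2,w,b,e$ for which
\[
y=xw,\qquad p'(x_1)=w+xb+x^2e,\qquad p'(x_2)=w-xb .
\]
In these coordinates
\[
f=\bigl(f_0+(f_1+f_2)w+f_{12}w^2\bigr)+xb\,(f_1-f_2)+x^2e\,(f_1+f_{12}w)-(x^2b^2+x^3be)f_{12}.
\]
Theorem \ref{thm:main} asks that $f$ be divisible by $x^6$.
\begin{itemize}
\item For $d\le3$ this forces $f=0$.
\item For $d=4$ the first term must vanish and $f_1=f_2$, which leaves rank $8$.
\item For $d=5$ only the first term must vanish, which leaves rank $16$.
\item For $d\ge6$ there is no condition, and the rank is $4(d+1)$.
\end{itemize}
The generating function of these ranks is
\[
\frac{8s^4+4s^6-8s^7}{(1-s)^2}.
\]
The $a^0$ part of the numerator in \cite[Example 1.3]{HM}, evaluated at $q=t=s$, is $8s^6+4s^8-8s^9$. The two agree up to the factor $s^2$ given by the shift in Theorem \ref{thm:main}.

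\end{document}
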